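\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathcal{R}}
\def\HH{\mathcal{H}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cC{\mathcal{C}}

\begin{document}

\title{Extinction at criticality and complete convergence for the contact process in a random environment on acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the contact process with static i.i.d.\ infection and recovery rates on a Cayley graph of an acylindrically hyperbolic group, for instance a cocompact lattice of hyperbolic space. No moment or ellipticity condition is imposed, so the process on site or bond percolation clusters is included. We prove that the process dies out at the critical value $\lambda_1$, that the annealed survival probability is continuous, and that the infected set grows exponentially on the event of survival. We also prove that there is no strong survival at $\lambda_2$, and that for $\lambda>\lambda_2$ the complete convergence theorem holds in almost every environment. The two kinds of survival are characterized by the first and second moments of the quenched hitting probabilities.
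\end{abstract}

\section{Introduction}

The contact process of Harris \cite{Harris} models an infection that confers no immunity. Each infected site of a graph recovers at rate 1, and it transmits the infection along each incident edge at rate $\lambda$. Started from one site, the process \emph{survives} if with positive probability the infection never disappears. It \emph{survives strongly} if with positive probability that site is infected at arbitrarily large times. The two thresholds are denoted by $\lambda_1\le\lambda_2$, and Pemantle \cite{Pemantle} found that they can differ on trees.

For constant rates, the behavior at these thresholds is classical. Bezuidenhout and Grimmett \cite{BG} proved that the critical process on $\ZZ^d$ dies out, and their construction gives linear growth and complete convergence above criticality. On regular trees, extinction at $\lambda_1$ is due to Morrow, Schinazi and Zhang \cite{MSZ}. Zhang \cite{Zhang} excluded strong survival at $\lambda_2$ and proved complete convergence above it. Swart \cite{Swart} established extinction at $\lambda_1$ on all nonamenable groups.

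\subsection{Random environments}

Following Bramson, Durrett and Schonmann \cite{BDS}, suppose now that the rates are drawn at random and then frozen. It is a long-standing problem to find out whether the Bezuidenhout--Grimmett theory withstands such disorder. There are three questions.
\begin{enumerate}
\item[(Q1)] Does the critical process die out?
\item[(Q2)] Does the infection spread at positive speed whenever it survives?
\item[(Q3)] Does complete convergence hold whenever there is strong survival?
\end{enumerate}
The answer to (Q2) can be negative on $\ZZ$, and it was conjectured in \cite{BDS} to be positive on $\ZZ^d$ for $d\geq2$. Garet and Marchand \cite{GM} proved a shape theorem when all rates are supercritical, and they discuss the missing block construction. Yao and Chen \cite{YC} proved complete convergence in a half-space, and conjectured it in the whole space.

The obstacle is that the annealed process is not Markov, while the quenched process is not translation invariant. An infection that comes back to a region meets rates about which its own history carries information, some of it unfavorable. Progress has come in models where this can be avoided. If the environment is refreshed in time, the block construction can be adapted \cite{Remenik,SW}. In a half-space the blocks can be placed in disjoint regions \cite{YC}. On a Galton--Watson tree, the subtree below a newly infected vertex is an independent copy of the whole tree. Huang \cite{Huang} used this to prove exponential growth, extinction at $\lambda_1$, and absence of strong survival at $\lambda_2$.

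On a one-ended transitive graph there are no cut vertices, and it is not clear that a surviving infection can stay in any region that is guaranteed to be unexplored. To our knowledge, (Q1)--(Q3) have not been answered for general i.i.d.\ rates on any such graph. We answer them for a large class.

\subsection{Acylindrically hyperbolic groups}

Let $\Gamma$ be a finitely generated acylindrically hyperbolic group; the definition is recalled in Section \ref{geometry}. Examples are non-elementary hyperbolic groups, such as fundamental groups of closed hyperbolic manifolds of dimension at least two, as well as non-elementary relatively hyperbolic groups, mapping class groups of closed surfaces of genus at least two, and $\mathrm{Out}(F_n)$ for $n\ge2$ (see \cite{Osin}). Let $G$ be the Cayley graph of $\Gamma$ for any finite generating set, and let $o$ be the identity.

The environment $\omega$ consists of i.i.d.\ weights $w_{xy}=w_{yx}\in[0,\infty)$ on the edges and, independently, i.i.d.\ recovery rates $r_x\in(0,\infty]$ on the sites. We assume only that
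\begin{equation}\label{nondeg}
P(w_{xy}>0)>0\quad\text{and}\quad P(r_x<\infty)>0.
\end{equation}
An infected site $x$ recovers at rate $r_x$ and infects a neighbor $y$ at rate $\lambda w_{xy}$. A site with $r_x=\infty$ recovers instantly and transmits nothing. Sites with $r_x<\infty$ and edges with $w_{xy}>0$ are called \emph{open}, and the components that they form are the \emph{open clusters}.

Write $P_\omega$ for the quenched law, $P$ for the annealed law and $E$ for its expectation. Let $\xi^A_t$ be the process started from $A$, and put $\xi_t=\xi^{\{o\}}_t$ and $\Omega_\infty=\{\xi_t\ne\varnothing\text{ for all }t\}$. Define
\[
p_1(\lambda)=P(\Omega_\infty),\qquad p_2(\lambda)=P(o\in\xi_t\text{ for arbitrarily large }t),
\]
and $\lambda_\alpha=\inf\{\lambda:p_\alpha(\lambda)>0\}\in[0,\infty]$ for $\alpha=1,2$. By ergodicity, these are almost surely also the quenched thresholds for survival and strong survival from some site.

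\begin{theorem}\label{cont}
If $p_1(\lambda)>0$, then $p_1(\lambda')>0$ for some $\lambda'<\lambda$. In particular, if $\lambda_1<\infty$, the process at $\lambda_1$ dies out in almost every environment. The function $p_1$ is continuous on $[0,\infty)$.
\end{theorem}

\begin{theorem}\label{growth}
If $p_1(\lambda)>0$, there is a constant $c>0$ such that
\[
\liminf_{t\to\infty}t^{-1}\log|\xi_t|\ge c\qquad\text{$P$-a.s.\ on }\Omega_\infty .
\]
\end{theorem}

Balls in $G$ grow at most exponentially. So Theorem \ref{growth} implies that the farthest infected site moves away from $o$ at positive speed, which answers (Q2).

For the next result, let $\bar\nu_C$ be the upper invariant measure on an open cluster $C$, and let $\theta_\omega(A)=P_\omega(\xi^A_t\neq\varnothing\text{ for all }t)$.

\begin{theorem}\label{strong}
(i) If $p_2(\lambda)>0$, then $p_2(\lambda)=p_1(\lambda)$, and $p_2(\lambda')>0$ for some $\lambda'<\lambda$. In particular, if $\lambda_2<\infty$, there is no strong survival at $\lambda_2$.

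(ii) Let $\lambda>\lambda_2$. For almost every $\omega$, every open cluster $C$ and every finite $A\subset C$, the law of $\xi^A_t$ under $P_\omega$ converges weakly, as $t\to\infty$, to
\[
\theta_\omega(A)\,\bar\nu_C+(1-\theta_\omega(A))\,\delta_\varnothing .
\]
\end{theorem}

All three theorems come from one criterion. In Section \ref{geometry} we fix a hyperbolic word metric on $\Gamma$, and $S_n$ denotes its sphere of radius $n$ about $o$. If $\Gamma$ is hyperbolic, this can be the graph metric of $G$. Let $h(x,y)$ be the quenched probability that the process started from $x$ ever infects $y$, and set
\[
\tau_\alpha(y)=E\big[h(o,y)^\alpha\big],\qquad \phi_\alpha(n)=\sum_{y\in S_n}\tau_\alpha(y).
\]

\begin{theorem}\label{criterion}
For $\lambda>0$ and $\alpha\in\{1,2\}$, we have $p_\alpha(\lambda)>0$ if and only if $\sup_n\phi_\alpha(n)=\infty$.
\end{theorem}

Thus at $\lambda_1$ the expected number of sites of $S_n$ that are ever infected is bounded in $n$. For constant rates on a regular tree, Theorem \ref{criterion} corresponds to the known description of $\lambda_1$ and $\lambda_2$ by the decay rate of the hitting probabilities; see \cite{LS} and \cite[Section I.4]{Liggett}.

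The proof avoids conditioning on an explored region for as long as possible. Hitting probabilities are increasing in the environment, so $\tau_\alpha$ is supermultiplicative even though successive passages use the same rates. A fixed proportion of any sphere generates a free semigroup after multiplication by bounded spacers. Hence one large value of $\phi_\alpha$ produces a branching structure, and this structure persists when $\lambda$ is lowered slightly. Conversely, suppose that the process survives with $\phi_1$ bounded. Then its range is so sparse that it misses a neighborhood of some point at infinity. Survival is therefore possible inside a set that can be translated into unexplored territory again and again. This creates arbitrarily many branches and contradicts the bound on $\phi_1$.

Restarting the infection in unexplored territory, and deducing continuity from a finite block, are the methods of \cite{Huang} for trees. Our free semigroups are a version of Yang's extension construction \cite{Yang}; for the use of acylindrical hyperbolicity in Bernoulli percolation, see Choi and Seo \cite{CS}. The last step towards complete convergence follows the standard argument in \cite{SS} and \cite[Theorem I.1.12]{Liggett}. We do not decide (Q1)--(Q3) on $\ZZ^d$, nor whether $\lambda_1<\lambda_2$ in our setting.

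\medskip
Section \ref{model} constructs the process and Section \ref{geometry} contains the geometry. The block condition and the restart argument are in Sections \ref{block} and \ref{restart}. Theorems \ref{cont} and \ref{growth} are proved in Section \ref{weak}, and Theorem \ref{strong} in Section \ref{strongsec}. These last two sections also prove the two cases of Theorem \ref{criterion}.

\section{Model definition}\label{model}

We construct the processes for all $\lambda$ and $\omega$ together. To every site, and to every ordered pair of neighbors, attach an independent unit-intensity Poisson process on $(0,\infty)^2$. A point $(t,u)$ attached to $x$ is a recovery mark at time $t$ if $u\le r_x$. A point $(t,u)$ attached to $(x,y)$ is an arrow from $x$ to $y$ at time $t$ if $u\le\lambda w_{xy}$.

Write $(x,s)\to(y,t)$ if there are sites $x=x_0,\dots,x_k=y$ and times $s=t_0<\dots<t_k\le t_{k+1}=t$ with an arrow from $x_{i-1}$ to $x_i$ at time $t_i$ for $1\le i\le k$, and no recovery mark on $\{x_i\}\times(t_i,t_{i+1}]$ for $0\le i\le k$. The path is \emph{in $U$} if all $x_i$ belong to $U$. Then $\xi^A_t$ is the set of $y$ such that $(x,0)\to(y,t)$ for some $x\in A$. The process \emph{in $U$} uses only paths in $U$. We write
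\[
K^U_t(x,y)=P_\omega\big((x,0)\to(y,t)\text{ in }U\big).
\]
The \emph{data} of $U$ are the rates and Poisson processes of its sites and of the edges with both ends in $U$. Disjoint sets have independent data. To \emph{shift} the data by $(x,t)$ is to translate them by $x^{-1}$ and move the origin of time to $t$. This preserves $P$. We need three further facts.

\medskip\noindent\textit{No explosion.} For small $t$, the edges that carry an arrow during $[0,t]$ form a subcritical Bernoulli percolation under $P$. Hence only finitely many sites are infected in bounded time. On a finite set the process dies out. Consequently, up to a null set, $\Omega_\infty=\{|\RR|=\infty\}$, where
\[
\RR=\bigcup_{t\ge0}\xi_t
\]
is the \emph{range}. The range is connected in $G$, and $E|\RR\cap S_n|=\phi_1(n)$.

\medskip\noindent\textit{Positive correlations.} A function of $\omega$ is \emph{increasing} if it is nondecreasing in the weights and nonincreasing in the recovery rates. Examples are $h(x,y)$ and $K^U_t(x,y)$. By Harris's inequality, $E[f_1\cdots f_k]\ge Ef_1\cdots Ef_k$ for bounded nonnegative increasing functions $f_i$.

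\medskip\noindent\textit{Duality.} Let $\tilde\xi$ be built from independent Poisson processes in the same environment. Since the weights are symmetric, time reversal gives, for sets $A,A'$ of open sites,
\begin{equation}\label{dual}
P_\omega(\xi^A_{s+t}\cap A'\ne\varnothing)=P_\omega(\xi^A_s\cap\tilde\xi^{A'}_t\ne\varnothing).
\end{equation}
The same identity holds for the processes in $U$.

\section{Thin sets and free semigroups}\label{geometry}

By \cite[Theorem 1.2]{Osin}, $\Gamma$ is acylindrically hyperbolic if and only if it has a possibly infinite generating set whose Cayley graph is Gromov hyperbolic, has more than two boundary points, and carries an acylindrical action of $\Gamma$. Adding finitely many generators changes the metric by a bi-Lipschitz equivalence, which preserves these properties. We may therefore assume that this set contains the generators of $G$.

Let $d$ be its word metric, $|x|=d(o,x)$ and $S_n=\{x:|x|=n\}$. Spheres may be infinite. Neighbors in $G$ are at $d$-distance one. The words ``path'' and ``connected'' always refer to $G$.

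The Gromov product is $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$, and $(x|y)=(x|y)_o$. It satisfies
\begin{equation}\label{ident}
(x|y)_z+(x|z)_y=d(y,z),
\end{equation}
and hyperbolicity means that for some $\delta\ge1$ and all $x,y,z,v$,
\begin{equation}\label{hyp}
(x|z)_v\ge\min\{(x|y)_v,(y|z)_v\}-\delta .
\end{equation}
Acylindricity means that for every $D$ there are $\rho$ and $N$ such that
\begin{equation}\label{acyl}
\#\{g\in\Gamma:|g|\le D,\ d(s,gs)\le D\}\le N\qquad\text{whenever }|s|\ge\rho .
\end{equation}

By \cite[Theorem 1.1]{Osin}, $\Gamma$ contains infinitely many independent loxodromic elements $g_1,g_2,\dots$. That is, the sequences $(g_i^n)_{n\ge0}$ and $(g_i^{-n})_{n\ge0}$ converge to pairwise distinct boundary points. In particular $|g_i^n|\to\infty$. Moreover, for every $M$ there is $c_M$ that bounds all Gromov products between terms of two different sequences among the $2M$ sequences with $i\le M$. Define
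\[
O_i^\pm(L)=\{x:(x|g_i^{\pm n})\ge L\text{ for some }n\ge0\}.
\]
Every $x\in O_i^\pm(L)$ has $|x|\ge L$. Let $L>c_M+2\delta$, and let $x$ and $y$ lie in two different sets among the $O_i^\pm(L)$, $i\le M$. Two applications of \eqref{hyp} give
\begin{equation}\label{sep}
(x|y)\le c_M+2\delta .
\end{equation}
Since $(x|x)=|x|$, these $2M$ sets are disjoint.

We call a set \emph{thin} if it is disjoint from $O_i^-(L)$ for some $i$ and $L$. By increasing $L$, we see that a thin set stays thin when we add a finite set or pass to a bounded neighborhood.

\begin{lemma}\label{place}
Let $U$ be thin.

(i) For all $j$ and $L$ there is $\gamma\in\Gamma$ with $\gamma U\subset O_j^+(L)$.

(ii) For every $M$ there are $\gamma_1,\dots,\gamma_M$ and a finite connected set $W\supset\{o,\gamma_1,\dots,\gamma_M\}$ such that the sets $\gamma_iU$ are disjoint and $W\cup\gamma_1U\cup\dots\cup\gamma_MU$ is thin.
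\end{lemma}

\begin{proof}
Suppose that $U\cap O_i^-(L_0)=\varnothing$. For $x\in U$, \eqref{ident} gives
\[
(g_i^nx|g_i^n)=|g_i^n|-(g_i^{-n}|x)>|g_i^n|-L_0 .
\]
So for any $L'$ we have $g_i^nU\subset O_i^+(L')$ when $n$ is large. If $L'$ is large, this set misses $O_j^-(L')$. The same computation with $j$ in place of $i$ now proves (i). For (ii), take $L>c_M+2\delta$ and $\gamma_iU\subset O_i^+(L)$. These sets are disjoint from each other and from $O_1^-(L)$, and any finite $W$ can be added.
\end{proof}

The next lemma will show that a sparse range is thin.

\begin{lemma}\label{sparse}
Let $V\ni o$ be connected, and put $Z_n=|V\cap S_n|$. If $\sum_nZ_n2^{-n/(2\delta)}<\infty$ and $\liminf_nZ_n<\infty$, then $V$ is thin.
\end{lemma}

\begin{proof}
Put $\varrho(x,y)=2^{-(x|y)/(2\delta)}$. We first recall Frink's chain inequality: for $k\ge1$,
\begin{equation}\label{frink}
\varrho(z_0,z_k)\le2\Sigma,\qquad\text{where }\Sigma=\sum_{l=1}^k\varrho(z_{l-1},z_l).
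\end{equation}
To prove it, choose $l$ so that the terms before the $l$th sum to at most $\Sigma/2$, and so do the terms after it. By induction, $\varrho(z_0,z_{l-1})$, $\varrho(z_{l-1},z_l)$ and $\varrho(z_l,z_k)$ are each at most $\Sigma$, where an empty part is omitted. At most two applications of \eqref{hyp} give \eqref{frink}.

Suppose that $V$ is not thin. Fix $M$ and let $n>c_M+2\delta$. Choose $x_i\in V\cap O_i^-(n)$ for $i\le M$. Follow a path in $V$ from $x_i$ to $o$ until it first meets $S_n$, at $y_i$. If $y_i=y_j$ with $i\ne j$, then a self-avoiding path in $V\cap\{z:|z|\ge n\}$ joins $x_i$ to $x_j$. Neighbors $z,z'$ satisfy $(z|z')\ge|z|-1$. So \eqref{sep} and \eqref{frink} give
\[
2^{-(c_M+2\delta)/(2\delta)}\le\varrho(x_i,x_j)\le4\sum_{m\ge n}Z_m2^{-m/(2\delta)} .
\]
This is impossible for large $n$. Hence $Z_n\ge M$ for all large $n$. As $M$ is arbitrary, this contradicts $\liminf_n Z_n<\infty$.
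\end{proof}

To build free semigroups we use a standard local-to-global estimate (see \cite{GH}), whose proof we include.

\begin{lemma}\label{chain}
Suppose that $d(x_{l-1},x_l)\ge2C+2\delta+1$ for $1\le l\le k$, and $(x_{l-1}|x_{l+1})_{x_l}\le C$ for $0<l<k$. Then $d(x_0,x_k)\ge k$, and both $(x_0|x_k)_{x_1}$ and $(x_0|x_k)_{x_{k-1}}$ are at most $C+\delta$.
\end{lemma}

\begin{proof}
Suppose that $(x_0|x_l)_{x_{l-1}}\le C+\delta$, as is true for $l=1$. By \eqref{ident}, $(x_0|x_{l-1})_{x_l}>C+\delta$. Since $(x_{l-1}|x_{l+1})_{x_l}\le C$, inequality \eqref{hyp} forces $(x_0|x_{l+1})_{x_l}\le C+\delta$. This in turn gives $d(x_0,x_{l+1})\ge d(x_0,x_l)+1$. Induction, and reversal of the sequence, complete the proof.
\end{proof}

For a word $u$ whose letters lie in $\Gamma$, write $\bar u$ for their product and $\ell(u)$ for their number.

\begin{lemma}\label{free}
There are $s_1,s_2\in\Gamma$ and integers $Q,n_0$ with the following property. For $n\ge n_0$, the sphere $S_n$ can be partitioned into at most $Q$ sets, and for each such set $F$ there are $i,j\in\{1,2\}$ such that the alphabet $A=s_iFs_j$ satisfies:

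(i) $d(\bar u,\bar v)\ge\ell(u)+\ell(v)-1$ for nonempty words $u,v$ over $A$ with different first letters;

(ii) the set of products of all words over $A$ is thin.
\end{lemma}

\begin{proof}
Write $c=c_2$ and $D=2c+8\delta+1$, and take $\rho,N$ from \eqref{acyl}. Let $s_i$ be a positive power of $g_i$ with $|s_i|\ge\max\{D,\rho\}$. Let $n\ge n_0\ge D+2|s_1|+2|s_2|$.

\emph{Choosing the spacers.} Let $y\in S_n$. We have $(s_1^{-1}|s_2^{-1})\le c$ and $(s_1|s_2)\le c$. So by \eqref{hyp} we can choose $i,j$ with
\begin{equation}\label{spacer}
(s_i^{-1}|y)\le c+\delta,\qquad(y^{-1}|s_j)\le c+\delta .
\end{equation}
Put $b=s_iys_j$. Apply Lemma \ref{chain} to $o,s_i,s_iy,b$ with $C=c+\delta$, and then use \eqref{ident}. This gives
\begin{equation}\label{ends}
(b|s_i)>c+6\delta,\qquad(b^{-1}|s_j^{-1})>c+6\delta .
\end{equation}
Classify the points $y$ according to $(i,j,|b|)$. Since $\big||b|-n\big|\le|s_i|+|s_j|$, the number of classes is bounded independently of $n$, and $|b|\ge D$. If $b,b'$ come from the same class, possibly with $b=b'$, then \eqref{ends} and \eqref{sep} give
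\begin{equation}\label{nocancel}
(b^{-1}|b')\le c+2\delta .
\end{equation}

\emph{Separating the letters.} Suppose that $y,y'$ are in the same class and that $d(b,b')=d(ys_j,y's_j)<D$. By \eqref{spacer}, we have $(y|ys_j)\ge n-c-\delta$ and $|ys_j|\ge n+|s_j|-2c-2\delta$, and likewise for $y'$. Therefore
\[
(ys_j|y's_j)\ge n+|s_j|-2c-2\delta-D/2\ge n-c-\delta .
\]
By \eqref{hyp}, $(y|y')\ge n-c-3\delta$, so $d(y,y')\le2c+6\delta\le D$. Thus $g=y^{-1}y'$ satisfies $|g|\le D$ and $d(s_j,gs_j)\le D$. By \eqref{acyl}, each $y$ has at most $N$ such partners $y'$. Greedy coloring splits each class into $N+1$ sets $F$ such that distinct letters of $A=s_iFs_j$ are at distance at least $D$.

\emph{Proof of (i).} Let $u=b_1\cdots b_k$ and $v=b'_1\cdots b'_{k'}$ with $b_1\ne b'_1$. Consider the sequence
\[
\bar v,\ \dots,\ b'_1b'_2,\ b'_1,\ b_1,\ b_1b_2,\ \dots,\ \bar u .
\]
It has $k+k'-1$ steps, each of length at least $D$. At its interior points other than $b_1$ and $b_1'$, the Gromov product of the two adjacent terms is at most $c+2\delta$, by \eqref{nocancel}. Since $|b_1|=|b_1'|$,
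\[
(o|b'_1)_{b_1}=d(b_1,b'_1)/2>c+3\delta .
\]
If $k\ge2$, then also $(o|b_1b_2)_{b_1}\le c+2\delta$, and \eqref{hyp} gives $(b'_1|b_1b_2)_{b_1}\le c+3\delta$. The same argument applies at $b_1'$. Lemma \ref{chain} with $C=c+3\delta$ proves (i).

\emph{Proof of (ii).} Apply Lemma \ref{chain} to $o,b_1,b_1b_2,\dots,\bar u$ with $C=c+2\delta$. We obtain $(\bar u|b_1)\ge D-c-3\delta>c+5\delta$. With \eqref{ends} and \eqref{hyp}, this shows that $\bar u\in O_i^+(c+4\delta)$. That set is disjoint from $O_1^-(c+4\delta)$.
\end{proof}

\section{A block condition}\label{block}

Let $\alpha\in\{1,2\}$. An \emph{$\alpha$-block at rate $\lambda$} consists of a thin set $U\ni o$, a finite set $B\subset\Gamma$ and a time $T>0$ such that the sets $bU$, $b\in B$, are pairwise disjoint subsets of $U$, and
\begin{equation}\label{blockcond}
m:=\sum_{b\in B}E\big[K^U_T(o,b)^\alpha\big]>2 .
\end{equation}
A block at one rate is also a block at every larger rate.

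\begin{lemma}\label{findblock}
If $\sup_n\phi_\alpha(n)=\infty$ at a rate $\lambda>0$, then there is an $\alpha$-block at some rate $\lambda'<\lambda$.
\end{lemma}

\begin{proof}
The strong Markov property gives $h(o,xy)\ge h(o,x)h(x,xy)$. By Harris's inequality and translation invariance,
\begin{equation}\label{super}
\tau_\alpha(xy)\ge\tau_\alpha(x)\tau_\alpha(y).
\end{equation}
Also $\tau_\alpha>0$ everywhere, by \eqref{nondeg}. If $\phi_\alpha(n)=\infty$ for some $n$, then \eqref{super} shows that, for every $x$, the function $\phi_\alpha$ is infinite at some radius within $n$ of $|x|$. So in all cases $\limsup_n\phi_\alpha(n)=\infty$.

Let $\kappa=\min_i\tau_\alpha(s_i)$, and choose $n\ge n_0$ with $\phi_\alpha(n)>Q\kappa^{-2}$. By \eqref{super}, one of the alphabets of Lemma \ref{free} has $\sum_{a\in A}\tau_\alpha(a)>1$. We replace $A$ by a finite subset for which this still holds.

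Let $\Lambda_R$ be the ball of radius $R$ about $o$ in $G$. Let $h_R(x,y)$ be the quenched probability that the process in $x\Lambda_R$, started from $x$, infects $y$ by time $R$. By monotone convergence, we can fix an integer $R$ such that
\[
m_0:=\sum_{a\in A}E\big[h_R(o,a)^\alpha\big]>1 .
\]
Fix a letter $a_0$ whose term in this sum is positive. Define
\[
U=\bigcup_v\bar v\Lambda_R,\qquad b_u=\bar u\,a_0^R\quad(u\in A^k),
\]
where $v$ ranges over all words over $A$, including the empty word, and $k$ will be chosen below.

The set $U$ is thin by Lemma \ref{free}(ii), and $b_uU\subset U$. Let $u\ne u'$ be in $A^k$, and let $v,v'$ be any words. After their common prefix is removed, the words $ua_0^Rv$ and $u'a_0^Rv'$ each have at least $R+1$ letters. By Lemma \ref{free}(i), their products are at $d$-distance at least $2R+1$. Hence $b_uU$ and $b_{u'}U$ are disjoint.

Let $o=x_0,x_1,\dots,x_{k+R}=b_u$ be the partial products of $ua_0^R$, and put $H=(k+R)R+1$. Restart the process on reaching each $x_l$, and ask that $b_u$ have no recovery mark for one unit of time after it is reached. Then $b_u$ is infected at one of the times $1,\dots,H$. Hence
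\[
\sum_{t=1}^HK^U_t(o,b_u)\ge\exp(-r_{b_u})\prod_{l=1}^{k+R}h_R(x_{l-1},x_l).
\]
Raise this to the power $\alpha$. The left side is then at most $H\sum_tK^U_t(o,b_u)^\alpha$, and every factor on the right is increasing in $\omega$. Taking expectations and summing over $u$, we get
\[
H\sum_{t=1}^H\sum_{u\in A^k}E\big[K^U_t(o,b_u)^\alpha\big]\ge E\big[e^{-\alpha r_o}\big]\,E\big[h_R(o,a_0)^\alpha\big]^R\,m_0^k .
\]
The right side grows exponentially in $k$, while $H$ grows linearly. So for large $k$, some $T\le H$ satisfies \eqref{blockcond} with $B=\{b_u:u\in A^k\}$.

A path uses finitely many arrows, so almost surely every path at rate $\lambda$ is present at some smaller rate. By monotone convergence, \eqref{blockcond} still holds at some $\lambda'<\lambda$.
\end{proof}

The different branches of a block share part of the environment, so they do not form a branching process. A two-term inclusion--exclusion bound is enough in its place.

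\begin{lemma}\label{useblock}
Let $(U,B,T)$ be an $\alpha$-block at rate $\lambda$, and let $\zeta_t$ be the process in $U$ started from $o$.

(i) If $\alpha=1$, then $\liminf_{t\to\infty}t^{-1}\log|\zeta_t|\ge(\log2)/T$ with positive probability.

(ii) If $\alpha=2$, then $\inf_{t\ge0}K^U_t(o,o)>0$ with positive probability. In particular, $\zeta$ survives strongly.
\end{lemma}

\begin{proof}
Take $\alpha$ independent copies of the Poisson processes, in the same environment. For $u\in B^k$ and $b\in B$, call the word $ub$ \emph{good} if in every copy
\[
(\bar u,kT)\to(\bar ub,(k+1)T)\quad\text{in }\bar uU .
\]
Attach an independent fair coin to each nonempty word. Let $q_k$ be the probability that some word of length $k$ has all its nonempty prefixes good and showing heads. Then $q_0=1$ and $q_{k+1}\le q_k$.

Fix $k$. Let $E_b$ be the event that the word $b$ is good and shows heads. Let $F_b$ be the event that, for some $v\in B^k$, the word $bv'$ is good and shows heads for every nonempty prefix $v'$ of $v$. The event $F_b$ depends only on the rates in $bU$, the Poisson points of $bU$ after time $T$, and the coins of proper extensions of $b$. So the events $F_b$ are independent, and each has probability $q_k$.

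Given $\omega$, the events $E_b$ and $F_b$ are independent, and their conditional probabilities are increasing in $\omega$. Hence
\[
P(E_b\cap F_b)\ge\tfrac12E\big[K^U_T(o,b)^\alpha\big]q_k .
\]
Now $q_{k+1}=P(\bigcup_b(E_b\cap F_b))$. It follows by induction that $q_k>0$ for all $k$, and Bonferroni's inequality gives
\[
q_k\ge q_{k+1}\ge\frac m2q_k-|B|^2q_k^2 .
\]
Thus $q_k\ge(m/2-1)|B|^{-2}$ for all $k$. Since $B$ is finite, with positive probability there is an infinite word whose nonempty prefixes are all good and all show heads.

(i) We use the coins to measure growth, as in \cite{Lyons}. Call an infinite word good if all its nonempty prefixes are good. Let $N_k$ be the number of words of length $k$ that begin a good infinite word. Given everything except the coins, the probability that some good infinite word shows only heads is at most $2^{-k}N_k$, for each $k$. Hence $\inf_k2^{-k}N_k>0$ with positive probability. For $t\in[kT,(k+1)T]$, each word $u$ counted by $N_k$ provides a site of $\zeta_t$ in $\bar uU$. These sets are disjoint for distinct $u\in B^k$. So $|\zeta_t|\ge N_k$, which proves (i).

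(ii) Let $f(\omega)$ be the quenched probability that a good infinite word exists. Then $P(f>0)>0$, and $f>0$ implies $r_o<\infty$. If such a word exists, the two copies of $\zeta_{kT}$ intersect for every $k$. By \eqref{dual}, $K^U_{2kT}(o,o)\ge f(\omega)$. Therefore $K^U_t(o,o)\ge e^{-2Tr_o}f(\omega)$ for all $t$. Finally, $P_\omega(o\in\zeta_n\text{ for infinitely many integers }n)\ge\inf_tK^U_t(o,o)$.
\end{proof}

\section{Restarting in unexplored territory}\label{restart}

Fix $\lambda>0$. List the range as $y_0=o,y_1,y_2,\dots$ in order of first infection, and let $\sigma_k$ be the first infection time of $y_k$. If the range is finite, the list is continued with a dummy value. Let $\HH_k$ be generated by $(y_l,\sigma_l)_{l\le k}$, together with the rates and the entire Poisson processes of the sites $y_0,\dots,y_{k-1}$ and of all edges touching them. Let $\HH_\infty$ be generated by all the $\HH_k$.

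We call an event \emph{observable} if, on $\Omega_\infty$, it agrees almost surely with an event in $\HH_\infty$. Every event concerning the processes started from $o$ at rates at most $\lambda$ is observable.

\begin{lemma}\label{fresh}
Let $U\ni o$ be thin. Let $\cA$ be an event that depends only on the data of $U$, such that $P(\cA)>0$ and $P_\omega(\cA)$ is increasing in $\omega$. Let $\cE$ be an observable event. Suppose that, outside a null set, $\cE$ occurs whenever there are $t$ and $x\in\xi_t$ such that the data shifted by $(x,t)$ lie in $\cA$. Then $\cE$ holds almost surely on $\Omega_\infty$.
\end{lemma}

\begin{proof}
For an integer $C\ge0$, call $k$ a \emph{$C$-record} if $|y_l|\le|y_k|+C$ for all $l\le k$. If the range is unbounded for $d$, there are infinitely many $0$-records. If it lies within distance $C$ of $o$, every index is a $C$-record. So it suffices to fix $C$ and prove that $\cE$ holds almost surely on the event that there are infinitely many $C$-records.

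Take $L>2c_2+6\delta+C$. By Lemma \ref{place}, choose $\gamma_i$ with $\gamma_iU\subset O_i^+(L)$ for $i=1,2$. Fix a self-avoiding path from $o$ to each $\gamma_i$. Take any final segment of either path and translate it to start at $o$; we call the result a \emph{template}. There are finitely many templates. Say that $k$ is \emph{exposed} if there is a template $\pi$, with last vertex $\gamma$, such that
\[
y_k(\pi\cup\gamma U)\cap\{y_0,\dots,y_{k-1}\}=\varnothing .
\]
This event belongs to $\HH_k$.

\emph{There are infinitely many exposed indices.} Let $k$ be a $C$-record, and write $y=y_k$ and $Y=\{y_0,\dots,y_k\}$. For $z\in y^{-1}Y$ we have $d(z,y^{-1})\le|y|+C$, and therefore $(z|y^{-1})\ge(|z|-C)/2$. If $y^{-1}Y$ contained points $z_1\in O_1^+(L)$ and $z_2\in O_2^+(L)$, then \eqref{hyp} would give
\[
(z_1|z_2)\ge(L-C)/2-\delta>c_2+2\delta,
\]
contrary to \eqref{sep}. So $y\gamma_iU\cap Y=\varnothing$ for some $i$.

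Translate the chosen path so that it runs from $y$ to $y\gamma_i$, and let $y_{k'}$ be its last vertex in $Y$. The rest of the path avoids $Y$, and so does $y\gamma_iU$. Hence $k'$ is exposed. Since $y_{k'}$ is within bounded distance of $y_k$ in the locally finite graph $G$, infinitely many $C$-records produce infinitely many exposed indices.

\emph{Each exposed index gives a fresh trial.} For a template $\pi$ ending at $\gamma$, let $\cA_\pi$ be the event that $(o,0)\to(\gamma,1)$ in $\pi$ and that the data shifted by $(\gamma,1)$ lie in $\cA$. It depends only on the data of $\pi\cup\gamma U$. Given $\omega$, its two requirements are independent, because they concern disjoint time intervals. Harris's inequality gives
\[
P(\cA_\pi)\ge E\big[K^\pi_1(o,\gamma)\big]P(\cA)>0 .
\]
Let $\epsilon>0$ be the minimum of $P(\cA_\pi)$ over all templates.

For fixed sites $x_0,\dots,x_k$, consider the event $\{y_0=x_0,\dots,y_k=x_k\}$. This event, and on it the times $\sigma_0,\dots,\sigma_k$, are determined by the rates and Poisson processes of $x_0,\dots,x_{k-1}$ and of the edges touching them. The data of the complement of $\{x_0,\dots,x_{k-1}\}$ are independent of these, and their law is invariant under shifts of time. Consequently, if $k$ is exposed with template $\pi$, then given $\HH_k$ the data shifted by $(y_k,\sigma_k)$ lie in $\cA_\pi$ with probability $P(\cA_\pi)$. In that case $\cE$ occurs.

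We have shown that $P(\cE\mid\HH_k)\ge\epsilon$ whenever $k$ is exposed. By martingale convergence, $P(\cE\mid\HH_\infty)\ge\epsilon$ almost surely on the event that there are infinitely many $C$-records. Since $\cE$ is observable and $\Omega_\infty\in\HH_\infty$ up to a null set, this conditional probability equals $1_\cE$ on $\Omega_\infty$. The lemma follows.
\end{proof}

\section{Exponential growth and continuous survival probability}\label{weak}

\begin{lemma}\label{unbounded}
If $p_1(\lambda)>0$, then $\sup_n\phi_1(n)=\infty$.
\end{lemma}

\begin{proof}
Let $Z_n=|\RR\cap S_n|$, and suppose that $EZ_n\le C$ for all $n$. Almost surely $\sum_nZ_n2^{-n/(2\delta)}<\infty$, and $\liminf_nZ_n<\infty$ by Fatou's lemma. By Lemma \ref{sparse}, $\RR$ is almost surely thin. There are only countably many sets $\Gamma\setminus O_i^-(L)$ with $L$ a positive integer. So one of them, say $V$, contains an infinite range with positive probability. Thus $V$ is a deterministic thin set containing $o$, and the process in $V$ survives.

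Fix $M$, and take $\gamma_1,\dots,\gamma_M$ and $W$ from Lemma \ref{place}(ii), applied to $V$. Let $U=W\cup\bigcup_i\gamma_iV$. Let $\cA$ be the event that, for every $i\le M$, we have $(o,0)\to(\gamma_i,1)$ in $W$, and the process in $\gamma_iV$ started from $(\gamma_i,1)$ has infinite range. Then $P_\omega(\cA)$ is a product of $M+1$ increasing functions, each with positive mean. Hence $P(\cA)>0$.

Apply Lemma \ref{fresh}, with $\cE$ the event that $\RR$ contains $M$ disjoint infinite connected sets. We find that $\cE$ holds almost surely on $\Omega_\infty$. Every $Z_n$ is finite, so each of these connected sets is unbounded for $d$, and therefore meets all sufficiently large spheres. Thus $\liminf_nZ_n\ge M$ on $\Omega_\infty$. Fatou's lemma gives $C\ge Mp_1(\lambda)$, which is false for large $M$.
\end{proof}

\noindent\textit{Proof of Theorems \ref{cont} and \ref{growth}, and of Theorem \ref{criterion} for $\alpha=1$.}
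If $p_1(\lambda)>0$, then $\sup_n\phi_1(n)=\infty$ by Lemma \ref{unbounded}. If $\sup_n\phi_1(n)=\infty$, then Lemma \ref{findblock} gives a $1$-block $(U,B,T)$ at some $\lambda'<\lambda$, and $p_1(\lambda')>0$ by Lemma \ref{useblock}(i). This proves the criterion and shows that $\{\lambda:p_1(\lambda)>0\}$ is open. In particular, $p_1(\lambda_1)=0$ when $\lambda_1<\infty$.

Suppose that $p_1(\lambda)>0$, and keep this block. Let $\cA$ be the event in Lemma \ref{useblock}(i) for the process in $U$ at rate $\lambda'$. Lemma \ref{fresh}, with
\[
\cE=\Big\{\liminf_{t\to\infty}t^{-1}\log|\xi_t|\ge(\log2)/T\Big\},
\]
proves Theorem \ref{growth}.

Next apply Lemma \ref{fresh} with the same $\cA$, and with $\cE$ the event that the process from $o$ survives at some rate strictly below $\lambda$. The hypothesis holds because a path from $(o,0)$ to $(x,t)$ is present at some smaller rate, and from $(x,t)$ the process survives at rate $\lambda'$. We obtain $p_1(\lambda)=\sup_{\lambda''<\lambda}p_1(\lambda'')$. So $p_1$ is left continuous where it is positive, and trivially so where it vanishes.

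Finally, since there is no explosion, $P(\xi_t\ne\varnothing)$ is continuous in $\lambda$ for each $t$. The infimum over $t$ of these functions is $p_1$. Thus $p_1$ is upper semicontinuous and nondecreasing, and hence right continuous. \qed

\begin{remark}
By monotone convergence, \eqref{blockcond} remains true when the paths are confined to a large finite subset of $U$. The condition then involves finitely many rates, so it is stable under small changes in total variation of the laws of $w_{xy}$ and $r_x$. For the contact process on Bernoulli site or bond percolation with parameter $p$, the survival region is therefore open in the pair $(\lambda,p)$.
\end{remark}

\section{No strong survival at $\lambda_2$}\label{strongsec}

We begin with a consequence of L\'evy's zero--one law under $P_\omega$. Suppose that an open site $x$ is infected at arbitrarily large times. Then almost surely:
\begin{enumerate}
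\item[(a)] every $y$ with $h(x,y)>0$ is eventually infected;
\item[(b)] every finite subset of the open cluster of $x$ is entirely infected at arbitrarily large integer times.
\end{enumerate}
Indeed, each time $x$ is infected, the conditional probability of subsequently infecting $y$, or of infecting the finite set at a later integer time, is bounded below by a positive number that does not depend on the time.

\medskip\noindent\textit{Proof of Theorem \ref{strong}(i), and of Theorem \ref{criterion} for $\alpha=2$.}
Suppose that $p_2(\lambda)>0$, and let $\psi(\omega)$ be the quenched probability that $o$ is infected at arbitrarily large times. By (a),
\[
h(o,y)\ge\psi(\omega)1\{h(o,y)>0\}.
\]
Both factors on the right are increasing in $\omega$, so
\[
\tau_2(y)\ge E[\psi^2]\,P(h(o,y)>0)\ge p_2(\lambda)^2\,\tau_1(y).
\]
Since $p_1(\lambda)\ge p_2(\lambda)>0$, Lemma \ref{unbounded} gives $\sup_n\phi_2(n)=\infty$.

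If $\sup_n\phi_2(n)=\infty$, then Lemma \ref{findblock} gives a $2$-block $(U,B,T)$ at some $\lambda'<\lambda$, and $p_2(\lambda')>0$ by Lemma \ref{useblock}(ii). This proves the criterion and shows that $\{\lambda:p_2(\lambda)>0\}$ is open.

To see that $p_2(\lambda)=p_1(\lambda)$, let $\cA$ be the event that the process in $U$, started from $o$, infects $o$ at arbitrarily large times. By Lemma \ref{fresh}, almost surely on $\Omega_\infty$ some open site is infected by $\xi$ at arbitrarily large times. That site lies in the open cluster of $o$. By (b), $o$ is also infected at arbitrarily large times. \qed

\medskip
For complete convergence we need finite sets that reinfect themselves with high probability, uniformly in time.

\begin{lemma}\label{seed}
Let $\lambda>\lambda_2$. For almost every $\omega$ with $\theta_\omega(\{o\})>0$, and every $\epsilon>0$, the open cluster $\cC$ of $o$ contains a finite set $D$ such that
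\begin{equation}\label{seedeq}
P_\omega(\xi^D_t\cap D\ne\varnothing)\ge1-\epsilon\qquad\text{for all }t\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Take a $2$-block $(U,B,T)$ at rate $\lambda$. By Lemma \ref{useblock}(ii), there is $\eta>0$ such that the increasing event $\{\inf_tK^U_t(o,o)\ge\eta\}$ has positive probability. Choose $M$ with $(1-\eta)^M\le\epsilon$, and take $\gamma_1,\dots,\gamma_M$ and $W$ from Lemma \ref{place}(ii).

Let $\cA$ be the event that all sites and edges within $W$ are open and that
\[
\inf_tK^{\gamma_iU}_t(\gamma_i,\gamma_i)\ge\eta\qquad\text{for all }i\le M .
\]
It is an increasing event of the environment in the thin set $W\cup\bigcup_i\gamma_iU$, and it has positive probability by Harris's inequality. Suppose that $\cA$ occurs after a shift by $(x,t)$ with $x\in\xi_t$. Then $D=\{x\gamma_1,\dots,x\gamma_M\}$ lies in $\cC$. Given $\omega$, the processes in the disjoint sets $x\gamma_iU$ are independent, so $D$ satisfies \eqref{seedeq}.

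Let $\cE$ be the event that $\cC$ contains a finite set satisfying \eqref{seedeq}. It depends only on $\cC$ and the rates within $\cC$. By Theorem \ref{strong}(i) and (b), we have $\cC\subset\RR$ almost surely on $\Omega_\infty$. So $\cE$ is observable, and Lemma \ref{fresh} gives
\[
0=P(\Omega_\infty\setminus\cE)=E\big[\theta_\omega(\{o\})1_{\cE^c}\big].
\]
Letting $\epsilon$ run through a sequence tending to $0$ completes the proof.
\end{proof}

\noindent\textit{Proof of Theorem \ref{strong}(ii).}
By translation invariance, for almost every $\omega$ the following hold at every site $x$. First, survival from $x$ implies almost surely that $x$ is infected at arbitrarily large times. Second, the conclusion of Lemma \ref{seed} holds with $x$ in place of $o$. Fix such an $\omega$ and an open cluster $C$. If $\theta_\omega(\{x\})=0$ for all $x\in C$, the claim is immediate. Otherwise fix $\epsilon>0$, and take a finite $D\subset C$ satisfying \eqref{seedeq}.

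Let $A,A'\subset C$ be finite, and let $\xi^A$ and $\tilde\xi^{A'}$ be independent under $P_\omega$. Let $\sigma$ and $\tilde\sigma$ be the first integer times at which they contain $D$. Survival from a finite set implies survival from one of its sites. So by (b),
\[
P_\omega(\sigma<\infty)\ge\theta_\omega(A),\qquad P_\omega(\tilde\sigma<\infty)\ge\theta_\omega(A').
\]
Condition on $\sigma=s$ and $\tilde\sigma=s'$, where $s,s'\le t$. By the Markov property and \eqref{dual}, the sets $\xi^A_t$ and $\tilde\xi^{A'}_t$ then intersect with probability at least
\[
P_\omega(\xi^D_{2t-s-s'}\cap D\ne\varnothing)\ge1-\epsilon .
\]
On the other hand, they can intersect only if both are nonempty. Using \eqref{dual} once more and letting $\epsilon\to0$, we conclude that
\[
\lim_{t\to\infty}P_\omega(\xi^A_{2t}\cap A'\ne\varnothing)=\theta_\omega(A)\,\theta_\omega(A').
\]
By duality, $\theta_\omega(A')$ is the $\bar\nu_C$-probability that some site of $A'$ is infected. By inclusion--exclusion, these limits determine the limits of all cylinder probabilities, and they are those of $\theta_\omega(A)\bar\nu_C+(1-\theta_\omega(A))\delta_\varnothing$. \qed

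\begin{remark}
Suppose that $\lambda_1<\lambda\le\lambda_2$. Then $P_\omega(o\in\xi_t)\to0$ almost surely, by Theorem \ref{strong}(i). Complete convergence would make this limit equal to $\theta_\omega(\{o\})^2$, which is positive with positive probability. So within the survival region, complete convergence holds exactly when $\lambda>\lambda_2$.
\end{remark}

\end{document}
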